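# The Laplace spectrum does not determine the lengths of closed geodesics

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension at least four, we construct closed connected Riemannian manifolds that have the same Laplace spectrum but different sets of lengths of closed geodesics. The examples can be aspherical or locally symmetric. In dimension at least six they can be isospectral on $p$-forms for all $p$, and on every tensor bundle. There are also Einstein examples with finite fundamental group. Finally, the Poisson relation for the wave trace can be a strict inclusion in every dimension at least three.

## 1. Introduction

Let $M$ be a closed connected Riemannian manifold with Laplacian $\Delta\ge0$. Let $\mathcal L(M)$ be the set of lengths of its nonconstant closed geodesics, iterates included. This set, which records no multiplicities, is called the *length set* or *weak length spectrum*. The Poisson relation of Chazarain [Ch] and Duistermaat–Guillemin [DG] states that the wave trace $w_M(t)=\operatorname{Tr}\cos(t\sqrt\Delta)$ satisfies
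$$
\operatorname{sing\,supp} w_M\subset\{0\}\cup\pm\mathcal L(M). \tag{1}
$$
This leads to two long-standing questions.

1. Does the spectrum of $\Delta$ determine $\mathcal L(M)$?
2. Is (1) always an equality?

They are Problems 1 and 2 in Sutton's paper [Su]. The first is also Problem 4.1 in Zelditch's survey [Z], and is raised in [SGS]. We answer both in the negative.

### Previous results

The answer to the first question is yes for:

- generic metrics (Colin de Verdière [CdV], Duistermaat–Guillemin [DG]);
- hyperbolic surfaces (Huber [H]), and locally symmetric spaces of noncompact type [DKV];
- flat manifolds (Miatello–Rossetti [MR]) and Heisenberg manifolds (Pesce [P]);
- generic bi-invariant metrics on compact Lie groups (Sutton [Su]), and certain lens spaces (Cianci [Ci]).

Pairs built by Sunada's method always have equal length sets; see [Su]. Recently Li, Wu and Zhou [LWZ] proved that, in dimension three, a shortest closed geodesic produces a wave-trace singularity if its length is below the conjugate radius.

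The known negative results concern other invariants. Isospectral manifolds can have different *multiplicities* of lengths (Gordon [Go]) and different covering spectra (de Smit–Gornet–Sutton [SGS]). The spectrum on forms of a single positive degree need not determine the length set [MR, GR].

The closest result on the second question is due to Koval and Vig [KV]. For each finite $N$, they construct convex planar domains whose wave trace is $C^N$ near the length of a periodic billiard orbit. To my knowledge, no counterexample to either question was known.

### New results

"Isospectral" means that the Laplacians on functions have the same eigenvalues with the same multiplicities. All manifolds in the following statements are closed and connected.

**Theorem A.** *There are isospectral aspherical $4$-manifolds $M_1,M_2$, both doubly covered by the same Riemannian nilmanifold, such that $\mathcal L(M_2)\subset\mathcal L(M_1)$ and*
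$$
\mathcal L(M_1)\setminus\mathcal L(M_2)=\{\pi\sqrt n:\ n\equiv1 \ (\mathrm{mod}\ 4),\ n\text{ is not a sum of two squares}\}.
$$
*The element $\pi\sqrt{21}$ of this set is the minimal length in a free homotopy class of $M_1$.*

In particular, the set of minimal lengths of free homotopy classes is not a spectral invariant either.

**Theorem B.** *There are isospectral $4$-manifolds $M_1,M_2$, both doubly covered by the product of the unit $2$-sphere and a square flat torus, such that $\mathcal L(M_2)\subset\mathcal L(M_1)$ and*
$$
\mathcal L(M_1)\setminus\mathcal L(M_2)=\{\pi\sqrt n:\ n\equiv1 \ (\mathrm{mod}\ 4),\ n\text{ is not a square}\}.
$$

**Theorem C.** *For every $d\ge6$ there are orientable locally symmetric $d$-manifolds $M_1,M_2$ with $\pi\sqrt7\in\mathcal L(M_1)\setminus\mathcal L(M_2)$ whose Hodge Laplacians on $p$-forms are isospectral for all $p$. Their rough Laplacians and their Lichnerowicz Laplacians are also isospectral on every tensor bundle.*

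**Theorem D.** *There are isospectral quotients $M_1,M_2$ of a product of three unit $3$-spheres, with fundamental groups of order $16$, such that $\pi/\sqrt2\in\mathcal L(M_1)\setminus\mathcal L(M_2)$. These manifolds are Einstein.*

**Theorem E.** *In every dimension $d\ge4$ there are isospectral manifolds with different length sets. In every dimension $d\ge3$ there is a manifold whose wave trace is $C^\infty$ near the length of one of its closed geodesics.*

### The idea

Theorem A uses the mechanism behind Gornet's isospectral deformations [G, Theorem 3.1 and Corollary 3.3]. Take a lattice in a strictly nonsingular nilpotent Lie group and move it by volume-preserving automorphisms that fix the centre. The part of the spectrum with nontrivial central character does not change. Only the spectrum of the quotient by the centre can change.

Gornet keeps this second part fixed. We let it vary, and use an equivariant form of the splitting. On a Heisenberg manifold we compare two involutions. The heat trace twisted by the first does not depend on the shape of the lattice. The heat trace twisted by the second comes entirely from the quotient torus, so it can be tuned independently of the first. After adding a circle factor, one shape makes the two traces equal, by Jacobi's two-square theorem. This equality does not come from a correspondence between closed geodesics, and the lengths turn out to differ.

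Theorems B and C use a similar identity of twisted traces on the sphere. The comparison of quotients through twisted traces is standard; see [MR, GR].

## 2. Preliminaries

Let $\sigma$ be an isometry of a closed Riemannian manifold $X$. With $q=e^{-t}$, $t>0$, put
$$
Z_\sigma(q)=\operatorname{Tr}\big(\sigma^*e^{-t\Delta}\big).
$$
Let $E(\sigma)$ be the set of numbers $\ell^2/\pi^2$ for which there is a geodesic $c:\mathbb R\to X$ of constant speed $\ell\ge0$ with
$$
c(s+1)=\sigma(c(s))\quad\text{for all }s.
$$
Thus $0\in E(\sigma)$ exactly when $\sigma$ has a fixed point.

**Lemma 1.** *(a) On a Riemannian product, $Z_{(\sigma,\sigma')}=Z_\sigma Z_{\sigma'}$ and $E(\sigma,\sigma')=E(\sigma)+E(\sigma')$.*

*(b) If a finite group $G$ acts freely and isometrically on $X$, then*
$$
\operatorname{Tr}e^{-t\Delta_{X/G}}=\frac1{|G|}\sum_{\sigma\in G}Z_\sigma,
\qquad
\mathcal L(X/G)=\Big\{\pi\sqrt e:\ 0<e\in\bigcup_{\sigma\in G}E(\sigma)\Big\}.
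$$
*In particular, two free isometric involutions with the same $Z_\sigma$ have isospectral quotients.*

*Proof.* The heat operator of a product is a tensor product. A geodesic in a product is a pair of geodesics, and squared speeds add. This proves (a).

For (b), the operator $|G|^{-1}\sum\sigma^*$ is the projection onto invariant functions. The geodesics $\mathbb R/\mathbb Z\to X/G$ are exactly the projections of geodesics satisfying $c(s+1)=\sigma c(s)$ for some $\sigma\in G$. Finally, the heat trace determines the spectrum. ∎

Write
$$
\theta_3(q)=\sum_{n\in\mathbb Z}q^{n^2},\qquad
\theta_4(q)=\sum_{n\in\mathbb Z}(-1)^nq^{n^2}.
$$
Let $\mathcal S_0=\{0,4,16,\dots\}$ and $\mathcal S_1=\{1,9,25,\dots\}$ be the sets of even and odd squares.

On the circle $C=\mathbb R/2\pi\mathbb Z$, let $\eta(\phi)=\phi+\pi$ and $r(\phi)=-\phi$. The eigenfunctions $e^{in\phi}$ and the affine geodesics give the following table.

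| $\sigma$ | $Z_\sigma$ | $E(\sigma)$ |
|---|---|---|
| $\mathrm{id}$ | $\theta_3$ | $\mathcal S_0$ |
| $\eta$ | $\theta_4$ | $\mathcal S_1$ |
| $r$ | $1$ | $\{0\}$ |

We use two classical theorems of Jacobi. The first is the two-square theorem [HW, Theorem 278]: for $n\ge1$,
$$
\#\{(j,k)\in\mathbb Z^2:j^2+k^2=n\}=4\sum_{d\mid n,\ d\text{ odd}}(-1)^{(d-1)/2}. \tag{2}
$$
The second is the derivative formula $\theta_1'=\theta_2\theta_3\theta_4$ [WW, §21.41]. After division by $2q^{1/4}$ it reads
$$
\sum_{l\ge0}(-1)^l(2l+1)q^{l(l+1)}=\theta_3(q)\theta_4(q)\sum_{l\ge0}q^{l(l+1)}. \tag{3}
$$

**Lemma 2.** *For $0<q<1$,*
$$
\theta_3(q)\theta_4(q)=\theta_4(q^2)^2=1+4\sum_{m\ge1}\sum_{k\ge0}(-1)^{m+k}q^{m(m+2k+1)}.
$$

*Proof.* In $\theta_3\theta_4=\sum_{m,n}(-1)^nq^{m^2+n^2}$, the terms with $m+n$ odd cancel under $m\leftrightarrow n$. In the remaining terms put $m=j+k$ and $n=j-k$. This gives the first equality.

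For the second, fix $n\ge1$ and put $m'=m+2k+1$. The terms of exponent $2n$ correspond to factorizations $2n=mm'$ with $m<m'$ of opposite parity. These correspond bijectively to the odd divisors $d$ of $n$, through $\{m,m'\}=\{d,2n/d\}$. The sign of such a term is
$$
(-1)^{m+k}=(-1)^{(m+m'-1)/2}=(-1)^{(d-1)/2}(-1)^n.
$$
By (2), the coefficient of $q^{2n}$ on the right is $(-1)^n\#\{(j,k):j^2+k^2=n\}$. This is also its coefficient in $\theta_4(q^2)^2$. ∎

## 3. Proof of Theorem A

### 3.1. Two involutions of a Heisenberg manifold

Let $H=\mathbb R^3$ with group law and left-invariant metric
$$
(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+xy'),
$$
$$
g=dx^2+dy^2+(dz-x\,dy)^2.
$$
Its Laplacian is $\Delta=-\partial_x^2-(\partial_y+x\partial_z)^2-\partial_z^2$. For $a>0$, put $b=4\pi/a$ and
$$
\Gamma_a=a\mathbb Z\times b\mathbb Z\times2\pi\mathbb Z,\qquad N_a=\Gamma_a\backslash H.
$$
The lattice $\Gamma_a$ is the image of $\Gamma_1$ under the automorphism $(x,y,z)\mapsto(ax,y/a,z)$, which fixes the centre.

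The maps $\rho_0(x,y,z)=(-x,-y,z)$ and
$$
\kappa(x,y,z)=(x,-y,-z)
$$
are isometric automorphisms preserving $\Gamma_a$. Composing $\rho_0$ with a central translation gives
$$
\rho(x,y,z)=(-x,-y,z+\pi).
$$
Both $\rho$ and $\kappa$ descend to isometric involutions of $N_a$.

**Lemma 3.** *For each $\gamma\in\Gamma_a$, the isometry $\gamma\rho$ of $H$ is conjugate by a left translation to $(x,y,z)\mapsto(-x,-y,z+\pi v)$, with $v$ an odd integer. In particular, $\rho$ acts freely on $N_a$.*

*Proof.* Write $\gamma=(aj,bk,2\pi n)$ and put $p_0=(aj/2,bk/2,0)$. Since $ab=4\pi$,
$$
\gamma\rho(p_0)=p_0\cdot(0,0,\pi v),\qquad v=1+2n-2jk.
$$
For all $p\in H$ we have $\rho(p_0p)=\rho(p_0)\rho_0(p)$. Hence $p_0^{-1}\gamma\rho(p_0p)=(0,0,\pi v)\rho_0(p)$. This map has no fixed point because $v\ne0$. ∎

### 3.2. Their traces

The next lemma is the equivariant form of Gornet's splitting: the first trace is independent of $a$, and the second is not. The Fourier decomposition in the proof is the usual one for Heisenberg manifolds; compare [GW].

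**Lemma 4.** *On $N_a$,*
$$
Z_\rho=\theta_3(q)\theta_4(q),\qquad Z_\kappa=\sum_{j\in\mathbb Z}q^{(2\pi j/a)^2}.
$$

*Proof.* A function on $N_a$ is a function on $\mathbb R^3$ satisfying
$$
F(x+a,y,z+ay)=F(x,y+b,z)=F(x,y,z+2\pi)=F(x,y,z).
$$
Since $2\pi/b=a/2$, it has an expansion
$$
F=\sum_{m,n\in\mathbb Z}F_{m,n}(x)\,e^{i(mz+any/2)},
\qquad F_{m,n+2m}(x)=F_{m,n}(x+a). \tag{4}
$$
Let $\mathcal H_m\subset L^2(N_a)$ be the subspace with a given $m$. On the coefficient $F_{m,n}$, the Laplacian acts as
$$
-\frac{d^2}{dx^2}+\Big(mx+\frac{an}2\Big)^2+m^2.
$$

Suppose $m\ne0$, and write $F_{m,n}(x)=f_n\big(x+\frac{an}{2m}\big)$. The condition in (4) becomes $f_{n+2m}=f_n$, and
$$
\sum_{n\in\mathbb Z}\int_0^a|F_{m,n}|^2\,dx=\sum_{n\bmod 2|m|}\int_{\mathbb R}|f_n|^2\,ds.
$$
Thus $\mathcal H_m$ is a sum of $2|m|$ copies of $L^2(\mathbb R)$. In this description,
$$
(\Delta f)_n=-f_n''+(m^2s^2+m^2)f_n,
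\qquad
(\rho^*f)_n(s)=(-1)^mf_{-n}(-s).
$$
Neither formula involves $a$.

The $k$-th Hermite eigenfunction has eigenvalue $m^2+|m|(2k+1)$ and parity $(-1)^k$. Exactly two residues modulo $2|m|$ are fixed by $n\mapsto-n$, namely $0$ and $|m|$. Therefore
$$
\operatorname{Tr}\big(\rho^*e^{-t\Delta}|_{\mathcal H_m}\big)
=2\sum_{k\ge0}(-1)^{m+k}q^{m^2+|m|(2k+1)}.
$$

The space $\mathcal H_0$ is $L^2$ of the flat torus $\mathbb R^2/(a\mathbb Z\times b\mathbb Z)$. On this torus $\rho$ acts as $-I$. Only the constant Fourier mode contributes to the trace, and it contributes $1$. Summing over $m$ and applying Lemma 2 gives $Z_\rho=\theta_3\theta_4$.

The operator $\kappa^*$ exchanges $\mathcal H_m$ and $\mathcal H_{-m}$, so only $\mathcal H_0$ contributes to $Z_\kappa$. On the torus, $\kappa$ is $(x,y)\mapsto(x,-y)$. The contributing modes are $e^{2\pi ijx/a}$, which gives the second formula. ∎

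Now choose $a=2\pi$, so that $b=2$ and $Z_\kappa=\theta_3$. Write $N=N_{2\pi}$ and $\Gamma=\Gamma_{2\pi}$, and define
$$
M_1=(N\times C)/(\rho,r),\qquad M_2=(N\times C)/(\kappa,\eta).
$$
Both involutions are free, because $\rho$ and $\eta$ are. Both quotients have universal cover $H\times\mathbb R$, which is diffeomorphic to $\mathbb R^4$, so they are aspherical. Moreover,
$$
Z_{(\rho,r)}=(\theta_3\theta_4)\cdot1=\theta_3\cdot\theta_4=Z_{(\kappa,\eta)}.
$$
By Lemma 1, $M_1$ and $M_2$ are isospectral.

### 3.3. Their closed geodesics

Put $w=x+iy$. The Euler–Lagrange equations for a geodesic of $H$ say that
$$
h:=\dot z-x\dot y\ \text{ is constant},\qquad \ddot w=ih\dot w. \tag{5}
$$
Its squared speed is $\ell^2=|\dot w|^2+h^2$. If $h=0$ then $w$ is affine. If $h\ne0$ then $w$ is bounded.

We first find the geodesics satisfying
$$
w(s+1)=\varepsilon w(s),\qquad z(s+1)=z(s)+\pi v,
\qquad \varepsilon=\pm1,\ v\in\mathbb Z. \tag{6}
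$$
If $w$ is constant, then $\ell^2/\pi^2=v^2$.

Suppose $w$ is not constant. It is bounded by (6), so $h\ne0$ and $w=w_0+Re^{i(hs+\delta)}$ with $R>0$. Condition (6) forces $h=\pi u$ for a nonzero integer $u$ with $(-1)^u=\varepsilon$. If $\varepsilon=-1$, it also forces $w_0=0$. In either case,
$$
\pi v=h+\int_0^1x\dot y\,ds=h\Big(1+\frac{R^2}2\Big).
$$
Consequently $v/u>1$ and
$$
\frac{\ell^2}{\pi^2}=u^2(1+R^2)=u(2v-u)=v^2-(v-u)^2. \tag{7}
$$

**Lemma 5.** *On $N$:*

1. $E(\rho)=\{1,5,9,13,\dots\}$;
2. $E(\kappa)=\mathcal S_0$;
3. *every element of $E(\mathrm{id})$ is irrational or lies in $4\mathbb Z$.*

*Proof.* A geodesic counted by $E(\sigma)$ lifts to a geodesic of $H$ with $c(s+1)=\gamma\sigma c(s)$ for some $\gamma\in\Gamma$.

(1) By Lemma 3 we may assume (6), with $\varepsilon=-1$ and $v$ odd. Then $v^2\equiv1\pmod4$. In (7), $u$ is odd, so that value is also $1$ modulo $4$.

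Conversely, for each integer $j\ge0$, consider
$$
c_j(s)=\big(2\sqrt j\cos\pi s,\ \ 2\sqrt j\sin\pi s,\ \ (2j+1)\pi s+j\sin2\pi s\big).
$$
This curve satisfies (5) with $h=\pi$ and has squared speed $(4j+1)\pi^2$. It also satisfies $c_j(s+1)=(0,0,2\pi j)\,\rho(c_j(s))$.

(2) The isometry $\gamma\kappa$ changes the signs of the forms $dz-x\,dy$ and $dy$. So $h=0$. Then $\dot w$ is constant, and $\dot y=0$. Also $x(s+1)-x(s)\in2\pi\mathbb Z$. Thus $\ell\in2\pi\mathbb Z$. The geodesics $(2\pi js,0,0)$ realize all these values.

(3) Write $\gamma=(2\pi j,2k,2\pi n)$. If $(j,k)\ne(0,0)$, then $w$ is unbounded, so $h=0$ and
$$
\ell^2/\pi^2=4j^2+4k^2/\pi^2.
$$
This lies in $4\mathbb Z$ if $k=0$, and is irrational otherwise. If $j=k=0$, then (6) holds with $\varepsilon=1$ and $v$ even. Now $u$ is even too, so both $v^2$ and (7) lie in $4\mathbb Z$. ∎

By Lemmas 1 and 5, on $N\times C$ we have
$$
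E(\rho,r)=\{1,5,9,\dots\},\qquad E(\kappa,\eta)=\mathcal S_0+\mathcal S_1,
$$
and $E(\mathrm{id},\mathrm{id})$ contains no odd integer. The set $\mathcal S_0+\mathcal S_1$ consists of the odd sums of two squares, and is contained in $\{1,5,9,\dots\}$. Lemma 1(b) now gives the stated relation between $\mathcal L(M_1)$ and $\mathcal L(M_2)$. Note that $21$ is not a sum of two squares.

Finally, consider the free homotopy class of $M_1$ given by the deck transformation
$$
(x,y,z,\phi)\mapsto(-x,-y,z+11\pi,-\phi).
$$
By (7), a closed geodesic in this class has $\ell^2/\pi^2=121$, or $\ell^2/\pi^2=u(22-u)$ with $u\in\{1,3,5,7,9\}$. The least of these values is $21$, and $c_5$ attains it. A shortest loop in the class exists and is a closed geodesic. This completes the proof of Theorem A. ∎

## 4. Proofs of Theorems B and C

On the unit sphere $S^2$, let $\alpha=-I$ be the antipodal map and let $\beta=\operatorname{diag}(1,1,-1)$.

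**Lemma 6.** *We have $Z_\alpha=\theta_3\theta_4\,Z_\beta$. Moreover, $E(\alpha)=\mathcal S_1$ and $E(\beta)=E(\mathrm{id})=\mathcal S_0$.*

*Proof.* The spherical harmonics $Y_l^m$, $|m|\le l$, have eigenvalue $l(l+1)$. The map $\alpha$ multiplies $Y_l^m$ by $(-1)^l$, and $\beta$ multiplies it by $(-1)^{l+m}$. Hence
$$
Z_\alpha=\sum_{l\ge0}(-1)^l(2l+1)q^{l(l+1)},\qquad Z_\beta=\sum_{l\ge0}q^{l(l+1)}.
$$
The first claim is therefore (3).

A geodesic of speed $\ell>0$ satisfies $c(s+1)=\sigma c(s)$ exactly when $\sigma$ acts on its plane as rotation by $\ell$. Inspection of eigenvalues shows that the only such rotation is by $\pi$ for $\alpha$, and by $0$ for $\beta$ and $\mathrm{id}$. Of the three maps, only $\alpha$ has no fixed point. ∎

### Proof of Theorem B

On $X=S^2\times C\times C$, consider the free involutions
$$
\sigma_1=(\beta,\eta,\mathrm{id}),\qquad \sigma_2=(\alpha,r,r),
$$
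and put $M_i=X/\sigma_i$. By Lemma 6,
$$
Z_{\sigma_1}=Z_\beta\theta_4\theta_3=Z_\alpha=Z_{\sigma_2},
$$
so the quotients are isospectral. On the other hand,
$$
E(\sigma_1)=\mathcal S_0+\mathcal S_1+\mathcal S_0,\qquad
E(\sigma_2)=\mathcal S_1,\qquad E(\mathrm{id}_X)\subset4\mathbb Z.
$$
This already shows that $\pi\sqrt5\in\mathcal L(M_1)\setminus\mathcal L(M_2)$.

By the Gauss–Legendre three-square theorem, every positive $n\equiv1\pmod4$ is a sum of three squares, and exactly one of them is odd. Thus $E(\sigma_1)=\{1,5,9,\dots\}$, and the theorem follows from Lemma 1(b). ∎

### Proof of Theorem C

Let $S^2_{\sqrt2}$ be the sphere of radius $\sqrt2$. Let $F$ be a flat torus of dimension $d-6$ with all closed geodesics longer than $\pi\sqrt7$; it is a point if $d=6$. On
$$
X=S^2\times S^2_{\sqrt2}\times C\times C\times F
$$
consider
$$
\sigma_1=(\beta,\alpha,\eta,\mathrm{id},\mathrm{id}),\qquad
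\sigma_2=(\alpha,\beta,\eta,\eta,\mathrm{id}).
$$
These are free, orientation-preserving involutions. Put $M_i=X/\sigma_i$.

*Lengths.* Scaling the sphere by $\sqrt2$ doubles the sets $E$. A geodesic with $\ell^2/\pi^2=7$ is constant in $F$, so we may ignore that factor. Then $7=0+2+1+4\in E(\sigma_1)$, while
$$
E(\sigma_2)=\mathcal S_1+\{2e:e\in\mathcal S_0\}+\mathcal S_1+\mathcal S_1\subset3+8\mathbb Z,
\qquad E(\mathrm{id})\subset4\mathbb Z.
$$
Hence $\pi\sqrt7\in\mathcal L(M_1)\setminus\mathcal L(M_2)$.

*Functions.* Scaling the sphere by $\sqrt2$ replaces $q$ by $q^{1/2}$. Lemmas 6 and 2 give
$$
Z_\alpha(q^{1/2})=\theta_4(q)^2Z_\beta(q^{1/2}).
$$
It follows that
$$
Z_{\sigma_1}=Z_\beta(q)\,Z_\beta(q^{1/2})\,\theta_3(q)\,\theta_4(q)^3\,\operatorname{Tr}e^{-t\Delta_F}=Z_{\sigma_2}. \tag{8}
$$

*Tensors.* Let $V$ be any finite-dimensional unitary representation of $O(d)$, and let $\mathcal V$ be the associated bundle with the Levi-Civita connection. This includes every complexified tensor bundle and every bundle of forms.

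Let $D$ be the rough Laplacian $\nabla^*\nabla$, or the Lichnerowicz Laplacian
$$
\nabla^*\nabla-\sum_\nu(\mathcal R\omega_\nu)_*(\omega_\nu)_*.
$$
Here $\mathcal R$ is the curvature operator, and $(\omega_\nu)$ is an orthonormal basis of $\Lambda^2\cong\mathfrak{so}(d)$, acting on $V$. On forms, the Lichnerowicz Laplacian is the Hodge Laplacian. Sections over $M_i$ are the $\sigma_i$-invariant sections over $X$. As in Lemma 1, it suffices to show that $\operatorname{Tr}(\sigma_i^*e^{-tD})$ is independent of $i$.

Consider the frames made of an oriented orthonormal frame on each sphere and a fixed parallel orthonormal frame on the flat factors. They form a principal bundle $P$ with group $T=SO(2)\times SO(2)$, and $P$ is preserved by parallel transport. The weight decomposition $V=\bigoplus V_{j,k}$ under $T$ therefore gives a parallel decomposition $\mathcal V=\bigoplus\mathcal V_{j,k}$.

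The Lichnerowicz curvature term acts on $\mathcal V_{j,k}$ as the scalar $j^2+k^2/2$. So in both cases $D$ preserves the summands. On the trivial bundle $\mathcal V_{0,0}=X\times V_{0,0}$, it is the scalar Laplacian acting componentwise.

Each $\sigma_i$ reverses the orientation of both spheres and translates the flat factors. Thus both differentials map $P$ to $PJ$, for the same matrix
$$
J=\operatorname{diag}(1,-1,1,-1,1,\dots,1).
$$
Conjugation by $J$ inverts $T$. Hence $\sigma_i^*$ exchanges $\mathcal V_{j,k}$ and $\mathcal V_{-j,-k}$. As with $\kappa$ in Lemma 4, only weight zero contributes to the trace. On the fibre $V_{0,0}$ the action is by $J$, so
$$
\operatorname{Tr}(\sigma_i^*e^{-tD})=\operatorname{tr}(J|_{V_{0,0}})\,Z_{\sigma_i}.
$$
By (8), this is independent of $i$. ∎

## 5. Proof of Theorem D

Give $\mathbb{RP}^3$ constant curvature $1$. Let $A\in SO(4)$ rotate the first coordinate plane by $\pi/2$ and fix its orthogonal complement. Put
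$$
B_1=A^2=\operatorname{diag}(-1,-1,1,1),\qquad B_2=\operatorname{diag}(-1,1,-1,1).
$$

The traces of $g\in SO(4)$ on the spherical harmonics of degrees $0,1,2,\dots$ have generating function $(1-x^2)/\det(I-xg)$. The eigenspaces of $\mathbb{RP}^3$ are those of even degree. For $g=B_1,B_2,B_1B_2$, the generating function is $1/(1-x^2)$. For $g=A^{\pm1}$, it is
$$
\frac{1-x^2}{(1+x^2)(1-x)^2}=\frac1{1-x^2}+\frac{2x}{1-x^4},
$$
which has the same even part. So these five isometries of $\mathbb{RP}^3$ have a common twisted trace, which we call $U$. Let $U_0$ be the ordinary heat trace of $\mathbb{RP}^3$.

Let $G=\mathbb Z/4\times\mathbb Z/2$. It acts freely on $Y=S^3\times S^3\subset\mathbb C^2\times\mathbb C^2$, with $(j,k)$ acting as scalar multiplication by $(i^j,(-1)^k)$. Extend this action to $\mathbb{RP}^3\times Y$ in two ways, letting $(j,k)$ act on $\mathbb{RP}^3$ by
$$
A^j\quad\text{for }M_1,\qquad B_1^jB_2^k\quad\text{for }M_2.
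$$
The quotients $M_1,M_2$ are covered by $(S^3)^3$ with degree $16$, and satisfy $\operatorname{Ric}=2g$.

The kernels of the two actions on $\mathbb{RP}^3$ are $K_1=\langle(0,1)\rangle$ and $K_2=\langle(2,0)\rangle$. Write $Z^Y_g$ for the twisted traces on $Y$. By Lemma 1,
$$
8\operatorname{Tr}e^{-t\Delta_{M_\nu}}=U\sum_{g\in G}Z^Y_g+(U_0-U)\sum_{g\in K_\nu}Z^Y_g
\qquad(\nu=1,2).
$$
The isometry exchanging the two factors of $Y$ conjugates $K_1$ to $K_2$. Hence $M_1$ and $M_2$ are isospectral.

On $S^3$, a geodesic of speed $\ell>0$ with $c(s+1)=gc(s)$ requires $e^{i\ell}$ to be an eigenvalue of $g$. On $\mathbb{RP}^3$, it must be an eigenvalue of $g$ or $-g$. For a closed geodesic of $M_2$, the speeds in the three factors therefore lie in $\pi\mathbb Z$, $\frac\pi2\mathbb Z$ and $\pi\mathbb Z$ respectively. Thus
$$
\ell^2/\pi^2\in\mathbb Z\cup\big(\tfrac14+\mathbb Z\big).
$$
For $M_1$, the element $(1,0)$ acts as $(A,i,\mathrm{id})$. We have $\frac14\in E(A)$ and $\frac14\in E(i)$, so $\frac12\in E(A,i,\mathrm{id})$. Hence $\pi/\sqrt2\in\mathcal L(M_1)\setminus\mathcal L(M_2)$. ∎

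## 6. Proof of Theorem E

**Dimensions $d\ge4$.** Multiply both manifolds of Theorem A by a flat torus of dimension $d-4$ whose closed geodesics are all longer than $\pi\sqrt{21}$. The products are isospectral, and $\pi\sqrt{21}$ is a length for the first but not for the second. Their wave traces coincide. Applying (1) to the second product shows that the wave trace of the first is smooth near $\pi\sqrt{21}$.

**Dimension three.** Let $C_\lambda$ be the circle of radius $\lambda=\sqrt{3/2}$, and let $\eta$ again denote its half-turn. Put
$$
X=S^2\times C_\lambda,\qquad \sigma=(\beta,\eta),\qquad M=X/\sigma,\qquad \ell_0=\pi\sqrt{35/2}.
$$
Then $E(\mathrm{id}_X)\subset\mathbb Z$ and
$$
E(\sigma)=\{4j^2+\tfrac32k^2:\ j\in\mathbb Z,\ k\text{ odd}\}.
$$
The equation $4j^2+\frac32k^2=\frac{35}2$ has exactly eight integer solutions:
$$
(j,k)=(\pm2,\pm1),\qquad(j,k)=(\pm1,\pm3). \tag{9}
$$
Thus $\ell_0\in\mathcal L(M)\setminus\mathcal L(X)$.

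We have $2w_M=w_X+w_\sigma$, where $w_\sigma=\operatorname{Tr}(\sigma^*\cos t\sqrt\Delta)$. By (1), $w_X$ is smooth near $\ell_0$. Since $\beta$ has trace $1$ on each eigenspace of $S^2$,
$$
w_\sigma(t)=\frac12\sum_{l,n\in\mathbb Z}(-1)^n
\cos\Big(t\sqrt{(l+\tfrac12)^2+n^2/\lambda^2-\tfrac14}\Big).
$$

Let $W(t,x)$, $x\in\mathbb R^2$, be the inverse Fourier transform in $\xi$ of the smooth function $\cos\big(t\sqrt{|\xi|^2-1/4}\big)$. It solves
$$
(\partial_t^2+\Delta_{\mathbb R^2}-\tfrac14)W=0,\qquad W|_{t=0}=\delta_0,\qquad \partial_tW|_{t=0}=0.
$$
Hence $W$ is radial in $x$, vanishes for $|x|>|t|$, and is smooth off the cone $|x|=|t|$.

After integration against a test function of $t$, the multiplier $\cos\big(t\sqrt{|\xi|^2-1/4}\big)$ becomes a Schwartz function of $\xi$. Poisson summation therefore gives the following identity of distributions in $t$:
$$
w_\sigma(t)=2\pi^2\lambda\sum_{j\in\mathbb Z}\ \sum_{k\text{ odd}}(-1)^j\,W\big(t,(2\pi j,\pi\lambda k)\big).
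$$
The sum is locally finite in $t$. All terms except the eight listed in (9) are smooth near $\ell_0$. Those eight points have the same norm, so they give the same distribution $W(\cdot,x)$. Four occur with sign $+$ and four with sign $-$, so they cancel identically. Thus $w_M$ is smooth near $\ell_0$. ∎

**Remarks.** The two half-wave traces $\operatorname{Tr}e^{\pm it\sqrt\Delta}$ have wave front sets in opposite directions. Each therefore has the same singular support as $w_M$, and Theorem E holds for them as well.

This paper does not decide the first question in dimensions two and three, the second question for surfaces, or either question for simply connected manifolds.
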